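\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{remark}{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\OZ}{\vec{\mathbb Z}}
\newcommand{\R}{\mathbb R}
\newcommand{\Pp}{\mathbb P}
\newcommand{\Ee}{\mathbb E}
\newcommand{\Hcal}{\mathcal H}
\newcommand{\Scal}{\mathcal S}
\newcommand{\Rcal}{\mathcal R}
\newcommand{\Xcal}{\mathcal X}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\title[Explosion at criticality]{Explosion at criticality: first-passage percolation and frog models in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study growth processes that cross critical percolation clusters in zero time. For first-passage percolation with $F(0)=p_c$, we prove that infinity is reached in finite time whenever $\sum_kF^{-1}(p_c+2^{-k})<\infty$. Damron, Lam and Wang found this condition on $\Z^2$, where it is also necessary. We prove its sufficiency on every transitive graph with $p_c<1$ and on the oriented lattices. The same argument proves Junge's conjecture that the critical frog model with one particle per site explodes in all dimensions $d\ge2$. The critical Brownian frog model was conjectured to grow superlinearly. We show that it grows at least doubly exponentially, and that this is the true rate in the plane. If the waking distance is raised to the connection distance, it explodes in every dimension $d\ge2$.
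\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}

We consider growth processes in which reaching one point of a critical percolation cluster means reaching all of it. Time is spent only between clusters. As the process grows, it meets larger clusters and has more chances of a quick passage to the next one. The question is whether it \emph{explodes}, that is, reaches infinity in finite time.

The basic example is first-passage percolation whose weight distribution satisfies $F(0)=p_c$. On $\Z^2$, Zhang \cite{Zhang} showed that some such distributions explode and others do not. Damron, Lam and Wang \cite{DLW} proved that explosion on $\Z^2$ is equivalent to
\begin{equation}\label{eq:DLW}
 \sum_{k}F^{-1}(p_c+2^{-k})<\infty .
\end{equation}
Their proof uses planar near-critical percolation. The corresponding question in dimensions $d>2$ is raised in \cite{Junge} and \cite{BDH}. On the oriented square lattice, Junge \cite{Junge} obtained explosion for a range of power laws, assuming that a critical exponent exists.

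A second example is the Brownian frog model of Beckman, Dinan, Durrett, Huo and Junge \cite{BMF}, where a Brownian particle wakes a whole cluster of a Boolean model at once. They proved linear growth below the percolation threshold. Their main open question is the growth rate at the threshold, which was conjectured to be superlinear; see also \cite[Section 1]{Junge}. Junge introduced a lattice version and proved that it explodes on $\Z^2$ with four particles per site. With one particle per site he proved superlinear growth, and he conjectured explosion on the oriented and unoriented lattices of every dimension $d\ge2$.

Procaccia, Wang and Zhang \cite{PWZ} recently proved that planar percolative multi-particle DLA explodes at its critical density. They reveal only what the process has swallowed, and show that an aggregate of extent $V$ has so many contacts with the unexamined field that multiplying $V$ takes time $V^{-\eta}$. These times are summable along geometric levels. Their contact estimate comes from planar circuits. We follow their scheme with two substitutes for that estimate, neither of which depends on the dimension. This gives the sufficiency of \eqref{eq:DLW} beyond the plane and proves both frog conjectures.

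\subsection{Models and notation}

Throughout, $d\ge2$. The graph $G$ is either an infinite, connected, locally finite, vertex-transitive graph whose bond percolation threshold $p_c$ is less than one, or the oriented lattice $\OZ^d$, with edges from $x$ to $x+e_i$. Paths in $\OZ^d$ respect the orientation. We fix a root $0$.

\emph{First-passage percolation.}
The edges of $G$ carry independent, finite, nonnegative weights with distribution function $F$, where $F(0)=p_c$. Let $\rho$ be the infimum of the total weight over infinite self-avoiding paths from $0$. On $\Z^d$ and $\OZ^d$, let $T_n$ be the least weight of a path from $0$ to $\{\|x\|_\infty=n\}$. Put $F^{-1}(u)=\inf\{t:F(t)\ge u\}$, fix $k_0\ge1$ with $p_c+2^{-k_0}<1$, and write
\[
 a_k=F^{-1}(p_c+2^{-k}),\qquad k\ge k_0 .
\]

\emph{The critical frog model.}
Sample bond percolation on $G$ at $p_c$ and put one sleeping frog at each vertex. The frogs in the cluster of $0$ wake at time zero. Awake frogs perform independent rate-one simple random walks on $G$. When one of them visits a cluster, all frogs sleeping there wake. The model explodes if infinitely many frogs are awake at some finite time.

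\emph{The critical Brownian frog model.}
Join two points of $\R^d$ when their distance is at most $1$. Let $\eta$ be a Poisson process whose intensity $\lambda_c$ is the percolation threshold for this rule. A frog sleeps at each point of $\eta$, and an additional frog is awake at $0$. The frog from $x$ has its own standard Brownian motion $W^x$. Fix a \emph{waking distance} $r\in(0,1]$. Set $t(x,y)=0$ if $x,y\in\eta$ and $|x-y|\le1$, and otherwise set
\[
 t(x,y)=\inf\{s\ge0:|x+W^x_s-y|\le r\}.
\]
Let $T(x,y)$ be the infimum of $\sum_it(x_{i-1},x_i)$ over finite sequences with $x_0=x$, all later terms in $\eta$, and last term $y$. The frog at $y$ wakes at time $T(0,y)$. The radius is
\[
 M_t=\sup\{|y|:y\in\eta,\ T(0,y)\le t\},
\]
and explosion means that $M_t=\infty$ for some finite $t$.

The clusters are those of overlapping balls of radius $1/2$. Up to scaling, $r=1/2$ is the rule of \cite{BMF}, under which a frog must hit a ball. The value $r=1$ describes frogs that carry their balls with them. Removing the points near $0$, as in \cite{BMF}, amounts to conditioning on an event of positive probability and does not affect our results.

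\subsection{Main results}

Our first result shows that the planar condition forces explosion on all of these graphs. No moment assumption is needed.

\begin{theorem}\label{thm:fpp}
If $\sum_ka_k<\infty$, then $\rho<\infty$ almost surely. On $\Z^d$ and $\OZ^d$, whether or not the series converges, there is an almost surely finite $R$ such that
\begin{equation}\label{eq:fpp}
 T_{2^m}\le R+32(d+1)\sum_{k=k_0}^ma_k\qquad\text{for all }m\ge k_0 .
\end{equation}
\end{theorem}

\begin{remark}
By \cite{DLW}, no weaker condition suffices on all these graphs. The theorem covers $F(t)=p_c+t^a$ for every $a>0$, and $F(t)=p_c+\exp(-t^{-b})$ for every $0<b<1$, the two families considered by Zhang.
\end{remark}

The second result is Junge's conjecture, extended to transitive graphs.

\begin{theorem}\label{thm:frog}
The critical frog model on $G$ with one frog per vertex explodes almost surely. In particular, this holds on $\Z^d$ and $\OZ^d$ for every $d\ge2$.
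\end{theorem}

The third result proves superlinear growth of the critical Brownian frog model and determines the order of growth in the plane.

\begin{theorem}\label{thm:brownian}
Let $0<r<1$. There is $c=c(d,r)>0$ such that, almost surely,
\[
 \liminf_{t\to\infty}\frac{\log\log M_t}{t}\ge c .
\]
If $d=2$, then almost surely there is no explosion and
$\limsup_{t\to\infty}t^{-1}\log\log M_t\le C$, for a deterministic $C=C(r)<\infty$.
\end{theorem}

When $r=1$, a frog may need to move only a very short distance to wake the next cluster. This changes the planar behaviour.

\begin{theorem}\label{thm:touch}
If $r=1$, the critical Brownian frog model explodes almost surely in every dimension $d\ge2$.
\end{theorem}

\subsection{Open problems}
\begin{enumerate}
\item Theorem \ref{thm:fpp} gives sufficiency only. Is \eqref{eq:DLW} necessary on $\Z^3$?
\item For $r<1$, in which dimensions $d\ge3$ does the Brownian model explode?
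\item For $r<1$ and $d=2$, does $t^{-1}\log\log M_t$ converge?
\end{enumerate}

\subsection{Related work and the origin of the tools}

For weights in $\{0,1\}$, Chayes, Chayes and Durrett \cite{CCD} proved logarithmic growth of the critical passage time on $\Z^2$, and Chayes \cite{Chayes} proved a subpolynomial bound in general dimension. Explosion depends instead on the mass that $F$ puts just above zero. On trees \cite{Bramson} and on configuration models \cite{BDH}, the exact condition is known and is weaker than \eqref{eq:DLW}. The absence of an infinite critical cluster on quasi-transitive graphs was announced in \cite{OAI}. Our proofs do not use it.

Besides the scheme of \cite{PWZ}, we use the revealment inequality of Schramm and Steif \cite{SS}, with an exploration from a distant boundary as in \cite{DRT}. Our martingale is the density of percolation conditioned to be infinite, as in Kesten's incipient infinite cluster \cite{Kesten}. Resampling variables after a failure is familiar from \cite{MT}. Section \ref{sec:touch} uses the finite-set criterion of Duminil-Copin and Tassion \cite{DT}, whose continuum form is due to Ziesche \cite{Ziesche}, in a metric of the kind studied in \cite{GT}. There the contacts are joined across a buffer as in \cite[Section 6]{PWZ}.

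\subsection{Sketch of the proof ideas}

\emph{Measuring size.}
We explore the cluster of the root slightly above criticality. The size $V$ of the explored part is the conditional probability that the cluster is infinite, divided by a constant times the unconditional probability. It is a martingale with increments at most $1$. It therefore doubles before vanishing with probability at least $1/3$.

\emph{Repeating a failed trial cheaply.}
Suppose that a fraction $\eps$ of the edges can be crossed quickly even when closed. If a doubling trial fails, we cross all such edges that it examined, simultaneously. Their states no longer matter, so we may resample them and try again. The revealment inequality shows that the new trial is almost independent of the old one when $\eps\gg V^{-1/2}$. Each doubling thus needs only a few crossings, at edges of rarity $V^{-1/4}$. Summing over the doublings gives Theorems \ref{thm:fpp} and \ref{thm:frog}.

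\emph{Brownian frogs.}
A Brownian motion of rarity $2^{-k}$ covers a fixed distance in time of order $1/k$. The harmonic series then gives doubly exponential growth. For $r=1$ we use narrow gaps between clusters instead. We grow a set inwards from a distant sphere, and a contact estimate shows that it swallows the origin at a rate bounded below.

\subsection{Paper organization}
Section \ref{sec:prelim} collects three general tools. Section \ref{sec:path} constructs an infinite path that leaves the critical clusters only rarely. Theorems \ref{thm:fpp} and \ref{thm:frog} follow in Section \ref{sec:graphs}. Sections \ref{sec:brownian} and \ref{sec:touch} contain the proofs of Theorems \ref{thm:brownian} and \ref{thm:touch}.

\section{Preliminaries}\label{sec:prelim}

The letters $c,C$ denote positive deterministic constants, which may differ from line to line.

\subsection{Poisson exploration}\label{sec:poisson}
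Suppose that a Poisson process is revealed in successive regions, each chosen measurably from what has already been seen, and that the procedure stops after finitely many steps. Given its record, the process in the remaining region is Poisson with the original intensity. This follows by induction from the restriction theorem \cite[Theorem 5.2]{LP}. We also use Harris's inequality, which says that increasing events of a Poisson process are positively correlated \cite[Theorem 20.4]{LP}. Finally, the mean of a bounded function of the process in a region of finite measure is continuous in the intensity.

\subsection{The revealment inequality}
Let $(\omega_i)_{i\in I}$ be countably many independent variables. Every square-integrable function of them has an orthogonal decomposition $f=\sum_Sf_S$ over finite sets $S\subset I$. Here $f_S$ depends only on the coordinates in $S$ and has mean zero in each of them. An \emph{algorithm} queries finitely many coordinates one at a time, choosing each query from the previous answers. The next lemma is a limiting form of \cite[Theorem 1.8]{SS}, with the same proof.

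\begin{lemma}\label{lem:SS}
Suppose that $f_n\to f$ in $L^2$ and that $f_n$ is determined by an algorithm with queried set $J_n$. If $\limsup_n\Pp(i\in J_n)\le\delta$ for every $i$, then
\[
 \sum_{|S|=k}\|f_S\|_2^2\le k\delta\|f\|_2^2,\qquad k\ge1 .
\]
\end{lemma}

\begin{proof}
Let $g=\sum_{S\in\mathcal F}f_S$, where $\mathcal F$ is a finite family of sets of size $k$. Let $\mathcal A_n$ be the record of the $n$th algorithm. Given $\mathcal A_n$, the unqueried coordinates keep their product law. Terms of $g$ with $S\cap J_n\ne\varnothing$ depend on fewer than $k$ of these coordinates. The other terms are therefore conditionally orthogonal to them, to each other and to constants. Hence
\[
 \Ee[g^2\mid\mathcal A_n]\ge\Ee[g\mid\mathcal A_n]^2
 +\sum_{S\in\mathcal F}\|f_S\|_2^2\one_{\{S\cap J_n=\varnothing\}} .
\]
Taking expectations gives $\limsup_n\|\Ee[g\mid\mathcal A_n]\|_2^2\le k\delta\|g\|_2^2$. Thus
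\[
 \|g\|_2^2=\Ee[fg]=\lim_n\Ee\bigl[f_n\Ee[g\mid\mathcal A_n]\bigr]
 \le\sqrt{k\delta}\,\|f\|_2\|g\|_2 .
\]
Let $\mathcal F$ increase to the family of all sets of size $k$.
\end{proof}

\subsection{Hitting a stationary set}
The following lemma lets the first frog find a favourable starting point.

\begin{lemma}\label{lem:hit}
\begin{enumerate}
\item Let $\Xcal$ be an almost surely nonempty set of vertices of $G$ with automorphism-invariant law. An independent simple random walk from $0$ hits $\Xcal$ almost surely.
\item Let $\Xcal$ be an almost surely nonempty stationary point process in $\R^d$, and let $r>0$. An independent Brownian motion from $0$ comes within distance $r$ of $\Xcal$ almost surely.
\end{enumerate}
\end{lemma}

\begin{proof}
Given $\Xcal$, let $u(x)$ be the hitting probability from $x$. Let $P$ be the one-step kernel in (1) and the time-one heat kernel in (2). Then $u\ge Pu$, and invariance gives $\Ee u(x)=\Ee Pu(x)$. So $u(x)=Pu(x)$ almost surely for each $x$.

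In (1), if the walk can step from $x$ to $y$, then $u(x)=1$ implies $u(y)=1$. These two events have equal probability, so they agree almost surely. Since $u=1$ on $\Xcal$ and the underlying graph is connected, $u\equiv1$.

In (2), $u=Pu$ almost everywhere and $u=1$ on some ball. Thus $Pu=1$ at some point. This forces $u=1$ almost everywhere, and then $u(0)\ge Pu(0)=1$.
\end{proof}

\section{A critical path with few bridges}\label{sec:path}

\subsection{The setting}
We use a setting that includes both bond and continuum percolation. Let $I$ be a countably infinite set of \emph{cells}, with arrows $i\to j$. Loops are allowed, and all in-degrees and out-degrees are at most $D$. Distances in $I$ ignore the directions, and we assume that they are finite.

Let $\mu$ be a nonatomic measure on a standard Borel space, which is partitioned into sets $(Q_i)_{i\in I}$ of finite measure. Write $[x]=i$ for $x\in Q_i$. We are given a measurable relation $x\to y$ that implies $[x]\to[y]$. Under $\Pp_\lambda$, let $\eta$ be a Poisson process of intensity $\lambda\mu$. In this section a path is a sequence of distinct vertices that follows the arrows. Put
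\[
 \theta_i(\lambda)=\Pp_\lambda(\text{an infinite path of points of $\eta$ starts in }Q_i),
 \qquad\theta(\lambda)=\sup_i\theta_i(\lambda),
\]
and $\lambda_c=\inf\{\lambda:\theta(\lambda)>0\}$. We assume that $0<\lambda_c<\infty$ and that there are only finitely many distinct functions $\theta_i$.

Add to each cell a vertex $b_i$, called a \emph{bridge}, with $[b_i]=i$. If at least one of $v,v'$ is a bridge, declare $v\to v'$ whenever $[v]\to[v']$. The points of $\eta$ and the bridges form a locally finite directed graph $\Gamma$.

The bridge $b_i$ has a \emph{label} $L_i\in(0,1]$. We assume that $L=(L_i)$ is independent of $\eta$ and finitely dependent. The latter means that, for some $\ell$, the labels on two sets at distance greater than $\ell$ are independent. We also assume that, for some $\eps_0\in(0,1)$,
\begin{equation}\label{eq:labels}
 \Pp(L_i\le\eps)\ge\eps\qquad\text{for all }i\in I\text{ and }0<\eps\le\eps_0 .
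\end{equation}
Let $D_1$ bound the size of a ball of radius $\ell$. A finite set $S\subset I$ contains at least $|S|/D_1$ cells at mutual distances greater than $\ell$. Hence
\begin{equation}\label{eq:miss}
 \Pp(L_i>\eps\text{ for all }i\in S)\le e^{-\eps|S|/D_1},\qquad0<\eps\le\eps_0 .
\end{equation}

Call a path in $\Gamma$ \emph{good} if, for every $k\ge1$, it contains at most $16k$ bridges with label greater than $2^{-k}$.

\begin{proposition}\label{prop:path}
At $\lambda=\lambda_c$, the graph $\Gamma$ almost surely contains an infinite good path.
\end{proposition}

\subsection{The exploration martingale}
Fix $\lambda>\lambda_c$, write $\theta=\theta(\lambda)>0$, and choose a cell $o$ with $\theta_o(\lambda)=\theta$. Begin by revealing $\eta$ in $Q_o$. At each later step, take the earliest revealed point $x$ that has not been processed, breaking ties by a fixed Borel order. Process it by revealing $\eta$ in $\{y:x\to y\}$. Stop when all revealed points have been processed. This exploration does not use the labels or the bridges.

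A \emph{state} $\sigma$ is the record of finitely many steps. We write $K(\sigma)$ for its revealed region and $\sigma_0$ for the initial state. Every revealed point can be reached from $Q_o$ through revealed points.

Let $f_\sigma$ be the indicator that some unprocessed point of $\sigma$ starts an infinite path whose later points lie outside $K(\sigma)$. On configurations consistent with $\sigma$, it equals the indicator that an infinite path starts in $Q_o$. Indeed, the last revealed point of such a path is unprocessed. By K\"onig's lemma, it is also the indicator that the exploration never stops. Define
\[
 V(\sigma)=\frac{\Ee_\lambda f_\sigma}{D^2\theta},
\]
where $\sigma$ is held fixed in the expectation. Let $\Hcal_\eps$ be generated by $L$ and by the points of $\eta$ in cells with $L_i>\eps$.

\begin{lemma}\label{lem:martingale}
\begin{enumerate}
\item Along the exploration, $V$ is a martingale of mean $D^{-2}$ whose increments have absolute value at most $1$.
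\item $V(\sigma)$ is at most the number of cells that contain a revealed point.
\item For every fixed state $\sigma$ and $0<\eps\le\eps_0$,
\begin{equation}\label{eq:concentration}
 \Ee\left|\frac{\Ee[f_\sigma\mid\Hcal_\eps]}{D^2\theta}-V(\sigma)\right|
 \le\frac{D_1\sqrt{V(\sigma)}}{\eps}.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
By Section \ref{sec:poisson}, $D^2\theta V(\sigma)$ is the conditional probability that an infinite path starts in $Q_o$. This gives the martingale property and the mean.

Suppose that processing $x$ leads from $\sigma$ to $\sigma'$. The region $K(\sigma')$ is determined by $\sigma$. Let $f^-$ be the indicator that an unprocessed point of $\sigma$ other than $x$ starts an infinite path with later points outside $K(\sigma')$. Then $f_{\sigma'}\ge f^-$. They differ only if an infinite path outside $K(\sigma')$ starts in one of the at most $D^2$ cells that are two arrows from $[x]$. This has probability at most $D^2\theta$. All possible values of $V(\sigma')$ therefore lie in an interval of length $1$, and so does their mean $V(\sigma)$. This proves (1).

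If $f_\sigma=1$, an infinite path outside $K(\sigma)$ starts one arrow away from a cell containing a revealed point. A union bound gives (2).

For (3), take the coordinates $\omega_i=\eta\cap(Q_i\setminus K(\sigma))$, and let $\Lambda_n\subset I$ be the ball of radius $n$ about $o$. For large $n$, define $f_n$ like $f_\sigma$, but only require the path to reach a cell outside $\Lambda_n$. Then $f_n\downarrow f_\sigma$. To determine $f_n$, first query the cells of $\Lambda_{n+1}\setminus\Lambda_n$. Then, for as long as possible, query a new cell $i\in\Lambda_n$ with an arrow to a cell from which a path of queried points leads outside $\Lambda_n$. Paths of length zero are included. For fixed $i$ and large $n$, the probability of querying $i$ is at most
\[
 \sum_{j:\,i\to j}\Pp_\lambda(\text{a path of $\eta$ leads from $Q_j$ to a cell outside }\Lambda_n),
\]
whose limit is at most $D\theta$. So Lemma \ref{lem:SS} applies to $f=f_\sigma$ with $\delta=D\theta$.

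Conditioning on $\Hcal_\eps$ keeps the term $f_S$ if all labels in $S$ exceed $\eps$, and annihilates it otherwise. By \eqref{eq:miss} and the inequality $\sum_kke^{-ak}\le a^{-2}$,
\[
 \operatorname{Var}\bigl(\Ee[f_\sigma\mid\Hcal_\eps]\bigr)
 \le\sum_{k\ge1}e^{-\eps k/D_1}\,kD\theta\,\Ee f_\sigma
 \le\frac{D_1^2D\theta\,\Ee f_\sigma}{\eps^2}.
\]
Divide by $(D^2\theta)^2$ and apply the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Repeating a doubling trial}
For $j\ge1$, say that $\sigma$ has \emph{level $j$} if $2^j\le V(\sigma)\le2^j+1$. Put $\eps_j=2^{-j/4}$, and assume that
\begin{equation}\label{eq:range}
 \eps_j\le\eps_0,\qquad 2^{j+1}<(D^2\theta)^{-1}.
\end{equation}
A \emph{trial} from a state of level $j$ continues the exploration until $V\ge2^{j+1}$, which is a success, or until the exploration stops, which is a failure. On an infinite exploration, $V\to(D^2\theta)^{-1}$ by L\'evy's zero--one law. The trial therefore ends almost surely. A success ends at level $j+1$, and a failure ends with $V=0$.

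\emph{Stage $j$} starts from a state $\sigma$ of level $j$, the labels $L$, and a configuration outside $K(\sigma)$. Run a trial. If it fails in a state $\sigma'$, replace the configuration in
\[
 \bigl(K(\sigma')\setminus K(\sigma)\bigr)\cap\bigcup_{i:\,L_i\le\eps_j}Q_i
\]
by an independent Poisson sample of intensity $\lambda\mu$, and run a new trial from $\sigma$. Continue until the first success. Let $N$ be the number of failures, and let $\eta^*$ be the final configuration outside $K(\sigma)$.

\begin{lemma}\label{lem:stage}
Fix a state $\sigma$ of level $j$ and assume \eqref{eq:range}. Let $L$ have its original law, and let $\eta$ be an independent Poisson process outside $K(\sigma)$. The event $\Scal$ that the first trial succeeds has probability $z\ge1/3$. The law of $(N,L,\eta^*)$ is within total variation distance $3D_12^{-j/4}$ of the following \emph{ideal law}: $N=n$ with probability $(1-z)^nz$, and, independently, $(L,\eta^*)$ has the law of $(L,\eta)$ given $\Scal$.
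\end{lemma}

\begin{proof}
Write $\eps=\eps_j$, $\Hcal=\Hcal_\eps$ and $Z=\Pp(\Scal\mid\Hcal)$. Let $\sigma'$ be the last state of the first trial. Then $\Ee V(\sigma')=V(\sigma)$ and
\begin{equation}\label{eq:endpoint}
 2^{j+1}\one_\Scal\le V(\sigma')\le(2^{j+1}+1)\one_\Scal .
\end{equation}
Hence $z\ge2^j/(2^{j+1}+1)\ge1/3$.

We next show that $Z$ is close to $z$. Set
\[
 X=\frac{\Ee[f_\sigma\mid\Hcal]}{D^2\theta},\qquad
 X'=\frac{\Ee[f_\sigma\mid\Hcal,\sigma']}{D^2\theta}.
\]
Given $\sigma'$, we have $f_\sigma=f_{\sigma'}$, and the labels and the configuration outside $K(\sigma')$ keep their original joint law. We may thus apply \eqref{eq:concentration} conditionally on $\sigma'$. With Jensen's inequality, this gives
$\Ee|X'-V(\sigma')|\le D_1\sqrt{V(\sigma)}/\eps$.
Since $\Ee[X'\mid\Hcal]=X$, a second use of \eqref{eq:concentration} yields
\[
 \Ee\bigl|\Ee[V(\sigma')\mid\Hcal]-V(\sigma)\bigr|
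 \le\Ee|V(\sigma')-X'|+\Ee|X-V(\sigma)|
 \le\frac{2D_12^{(j+1)/2}}{\eps}.
\]
By \eqref{eq:endpoint}, the left side is at least $2^{j+1}\Ee|Z-z|-1$. Therefore
\begin{equation}\label{eq:quenched}
 \Ee|Z-z|\le\frac{2D_12^{-j/2}}{\eps}=2D_12^{-j/4}.
\end{equation}

Now condition on $\Hcal$, and let $B$ be the union of the cells with label at most $\eps$. Given the record of a failed trial, the configuration in $B\setminus K(\sigma')$ is Poisson. After resampling, the configuration in $B\setminus K(\sigma)$ is thus Poisson and independent of that record. Each new trial consequently has the same conditional law as the first, and
\[
 \Pp\bigl(N=n,\ (L,\eta^*)\in\cdot\,\bigr)
 =\Ee\bigl[(1-Z)^n\one_\Scal;\ (L,\eta)\in\cdot\,\bigr].
\]
The stage never ends with probability $\Pp(Z=0)$. The ideal law is given by the same formula with $z$ in place of $Z$. Twice the total variation distance is therefore
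\[
 \Pp(Z=0)+\Ee\Bigl[Z\sum_{n\ge0}\bigl|(1-Z)^n-(1-z)^n\bigr|;\ Z>0\Bigr]
 =\frac{\Ee|Z-z|}{z},
\]
because the sum equals $|1/Z-1/z|$. Apply \eqref{eq:quenched} and $z\ge1/3$.
\end{proof}

\subsection{Passing through all the levels}

\begin{proof}[Proof of Proposition \ref{prop:path}]
Choose a cell $o$ and a sequence of intensities $\lambda\downarrow\lambda_c$, all larger than $\lambda_c$, along which $\theta_o(\lambda)=\theta(\lambda)$. Let $E_n$ be the event that a good path leads from a point of $\eta\cap Q_o$ to a cell outside $\Lambda_n$. We claim that
\begin{equation}\label{eq:uniform}
 \inf_n\Pp_{\lambda_c}(E_n)>0 .
\end{equation}
The event $E_n$ depends on finitely many cells. It is therefore enough to bound $\Pp_\lambda(E_n)$ below, by a constant independent of $n$, for all $\lambda$ in the sequence that are close enough to $\lambda_c$. If $\theta(\lambda)$ stays bounded below, paths without bridges suffice. So assume that $\theta(\lambda)\to0$.

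Fix $j_0\ge1$ such that $\eps_{j_0}\le\eps_0$ and
\[
 \sum_{j\ge j_0}\bigl(3D_12^{-j/4}+(0.82)^j\bigr)\le\frac12 .
\]
Given $n$, choose $J>j_0$ with $2^J>|\Lambda_n|$, and take $\lambda$ so close to $\lambda_c$ that $2^J<(D^2\theta)^{-1}$. Explore until $V\ge2^{j_0}$ or the exploration stops. We have $V(\sigma_0)\le1$, so by optional stopping level $j_0$ is reached with probability at least $D^{-2}/(2^{j_0}+1)$. Condition on this event, and run stages $j_0,\ldots,J-1$ in turn. Let $N_j$ be the number of failures in stage $j$.

\smallskip
\noindent\emph{Counting the failures.}
At the start of stage $j_0$, given the state, the labels and the unrevealed configuration have their original joint law. The ideal law of Lemma \ref{lem:stage} preserves this property, also given the failure counts, because success is determined by the final state. Apply that lemma successively. Running the same stage on two laws cannot increase their total variation distance. Thus $(N_j)_{j_0\le j<J}$ is within distance $\sum_{j\ge j_0}3D_12^{-j/4}$ of a sequence $(\tilde N_j)$ in which each term, given the past and the current state, is geometric with success probability at least $1/3$.

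The conditional mean of $(5/4)^{\tilde N_j}$ is at most $2$, so
\[
 \Pp(\tilde N_{j_0}+\cdots+\tilde N_j>4j)\le2^j(4/5)^{4j}\le(0.82)^j .
\]
Hence, with conditional probability at least $1/2$, all the stages end and
\begin{equation}\label{eq:failures}
 N_{j_0}+\cdots+N_j\le4j\qquad\text{for }j_0\le j<J .
\end{equation}

\smallskip
\noindent\emph{Returning to the original configuration.}
Number the failures consecutively through all the stages. Let $\Rcal_m$ be the set of vertices of the \emph{original} graph $\Gamma$ that can be reached from $\eta\cap Q_o$ by a walk with the following property. Its visits to bridges are assigned to distinct failures among the first $m$, and a bridge assigned to a failure in stage $j$ has label at most $\eps_j$. Call a cell \emph{modified} once some part of it has been resampled. The cell $o$ is never modified. We claim that, when exactly $m$ resamplings have been made:
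\begin{enumerate}
\item[(a)] $b_i\in\Rcal_m$ for every modified cell $i$;
\item[(b)] every currently revealed point in an unmodified cell belongs to $\Rcal_m$.
\end{enumerate}

Statement (b) follows from (a) by induction in the order of discovery. It is clear for the points in $Q_o$. Any other revealed point $y$ was found from an earlier point $x$ with $x\to y$. If $[y]$ is unmodified, then $y$ is an original point. It receives an arrow from $b_{[x]}\in\Rcal_m$ if $[x]$ is modified, and from $x\in\Rcal_m$ otherwise.

Statement (a) is vacuous for $m=0$. Suppose that failure $m+1$ occurs in stage $j$ and modifies the cell $i$. Then $L_i\le\eps_j$, and $[x]\to i$ for a point $x$ processed in that trial. By (a) and (b), the cell $[x]$ contains a vertex of $\Rcal_m$. This vertex has an arrow to $b_i$. Assigning that last step to failure $m+1$ shows that $b_i\in\Rcal_{m+1}$. The claim follows.

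At the end $V\ge2^J>|\Lambda_n|$. By Lemma \ref{lem:martingale}(2), some cell outside $\Lambda_n$ contains a revealed point. By the claim, it contains a vertex of $\Rcal_m$ for the final $m$. On the corresponding walk, bridges with label greater than $2^{-k}$ are assigned to stages $j<4k$. By \eqref{eq:failures}, there are at most $16k$ of them. Erasing loops gives a good path. Thus
\[
 \Pp_\lambda(E_n)\ge\frac1{2D^2(2^{j_0}+1)},
\]
which proves \eqref{eq:uniform}.

\smallskip
\noindent\emph{From positive probability to probability one.}
Subpaths of good paths are good, so the events $E_n$ decrease. On their intersection, K\"onig's lemma gives an infinite good path. The existence of such a path somewhere in $\Gamma$ does not depend on any finite set of cells, since an initial segment can be deleted. The field $(\eta\cap Q_i,L_i)_{i\in I}$ is finitely dependent, so this event is independent of itself. It therefore has probability one.
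\end{proof}

We will apply the proposition through the following bound. Suppose that the bridges of a good path have finite costs, and that for $k\ge k_0$ a label at most $2^{-k}$ implies a cost at most $\alpha_k$. List these bridges by decreasing label. Those after position $16k$ have label at most $2^{-k}$. If $R$ is the total cost of the first $16k_0$, then
\begin{equation}\label{eq:cost}
 \text{the bridges with label greater than $2^{-K}$ cost at most }
 R+16\sum_{k=k_0}^K\alpha_k\text{ in total.}
\end{equation}

\section{Explosion on graphs}\label{sec:graphs}

Take the edges of $G$ as cells, with $Q_e=\{e\}\times[0,1]$ and Lebesgue measure. Declare $e\to e'$ if the edges share an endpoint or, on $\OZ^d$, if $e$ ends where $e'$ starts. Let $x\to y$ exactly when $[x]\to[y]$. Calling an edge open when its cell contains a point gives bond percolation with $p=1-e^{-\lambda}$. There are finitely many orbits of edges, so Section \ref{sec:path} applies with $1-e^{-\lambda_c}=p_c$.

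The cells visited by an infinite path in $\Gamma$ form an infinite connected subgraph of $G$, or an infinite oriented path in $\OZ^d$. Proposition \ref{prop:path} therefore gives an infinite self-avoiding path $\gamma$ in $G$ all of whose closed edges correspond to bridges of one good path.

\begin{proof}[Proof of Theorem \ref{thm:fpp}]
Let the labels be independent and uniform on $(0,1)$. Give open edges weight zero, and give a closed edge $e$ the weight $F^{-1}(p_c+(1-p_c)L_e)$. These weights are independent with law $F$, and a label at most $2^{-k}$ implies a weight at most $a_k$.

If $G$ is unoriented, join $0$ to the start of $\gamma$ by a finite path. On $\OZ^d$, the set of possible starting points of $\gamma$ is nonempty and stationary, and the shift by $(1,\ldots,1)$ is ergodic. We may thus start $\gamma$ on the positive diagonal, which can again be reached from $0$. Letting $K\to\infty$ in \eqref{eq:cost} proves that $\rho<\infty$ when $\sum_ka_k<\infty$.

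On the lattices, the Borel--Cantelli lemma shows that, for all large $m$, every edge in $[-2^m,2^m]^d$ has label greater than $2^{-(d+1)m}$. By \eqref{eq:cost},
\[
 T_{2^m}\le R'+16\sum_{k=k_0}^{(d+1)m}a_k
\]
for a finite random $R'$. Since $a_k$ is nonincreasing, the sum is at most $2(d+1)\sum_{k=k_0}^ma_k$ for $m\ge2k_0$. Enlarging $R'$ to cover the remaining values of $m$ gives \eqref{eq:fpp}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:frog}]
Assign in advance to each vertex $x\ne0$ the walk that its frog will follow. Assign to $0$ an auxiliary walk, independent of the whole model. Let $h(x,y)$ be the first time that the walk assigned to $x$ visits $y$. For an edge $e$ from $x$ to $y$, put
\[
 Y_e=\begin{cases}h(x,y),&G=\OZ^d,\\
 \max\{h(x,y),h(y,x)\},&\text{otherwise},\end{cases}
 \qquad L_e=\min\{Y_e,1\}^3 .
\]
These labels are finitely dependent and independent of the percolation. Considering first jumps gives $\Pp(L_e\le\eps)\ge c\eps^{2/3}$, so \eqref{eq:labels} holds. A label at most $2^{-k}$, $k\ge1$, implies $Y_e\le2^{-k/3}$. After deleting an initial segment, \eqref{eq:cost} shows that $Y_e$ is summable over the closed edges of $\gamma$.

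Let $\Xcal$ be the set of starting points of infinite self-avoiding paths $(x_i)$ for which the sum of $h(x_i,x_{i+1})$ over closed edges is less than $1$. Its law is invariant, and it contains all sufficiently late vertices of $\gamma$. It is independent of the actual walk of the frog from $0$. By Lemma \ref{lem:hit}, that frog visits $\Xcal$ at a finite time $s$.

Suppose that the auxiliary walk makes no jump during $[0,1]$. Then no sum in the definition of $\Xcal$ uses this walk. All frogs on some infinite path are therefore awake by time $s+1$. The supposition has positive probability and is independent of the model, so the model explodes almost surely.
\end{proof}

\section{Doubly exponential growth of Brownian frogs}\label{sec:brownian}

\subsection{The lower bound}

\begin{proof}[Proof of the first assertion of Theorem \ref{thm:brownian}]
Partition $\R^d$ into a grid of half-open cubes $Q_i$ of diameter $1$. Let $x\to y$ if $|x-y|\le1$, and let $i\to j$ if the cubes are at distance at most $1$. With Lebesgue measure, this is the setting of Section \ref{sec:path}.

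Attach an independent Brownian motion $W^j$ to every cell $j$. If the cell is occupied, give $W^j$ to its lexicographically first frog. The other frogs receive further independent Brownian motions. Let $\zeta_j$ be the first time by which $W^j$ has come within distance $r$ of every point of the closed ball $\bar B(0,5)$. Then
\begin{equation}\label{eq:cover}
 e^{-C/s}\le\Pp(\zeta_j\le s)\le Ce^{-c/s},\qquad0<s\le1 .
\end{equation}
For the upper bound, the motion must travel distance $4$. For the lower bound, fix a finite $r/2$-net of the ball. At equally spaced times in $(0,s]$, require the motion to be within $r/2$ of the successive points of the net. Each requirement has conditional probability at least $e^{-C/s}$.

Using further independent uniform variables, call a cell \emph{selected} if its variable is smaller than those of all other adjacent cells. Distinct selected cells are not adjacent. Put
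\[
 Y_i=\max_{j:\,j\to i}\zeta_j,\qquad
 L_i=\begin{cases}e^{-\kappa/Y_i},&i\text{ is selected},\\1,&\text{otherwise}.\end{cases}
\]
These labels are finitely dependent and independent of $\eta$. By \eqref{eq:cover}, a sufficiently large fixed $\kappa$ gives
\begin{equation}\label{eq:two-sided}
 \eps\le\Pp(L_i\le\eps)\le C\eps^c\qquad\text{for small }\eps .
\end{equation}

Take an infinite good path. Delete an initial segment so that it starts at a point $x_*\in\eta$ and all its bridges have label at most $1/2$. These bridges lie in selected cells, so no two are consecutive. Consider steps $x\to b_i\to y$. The first frog in the cell of $x$ is in the cluster of $x$, and its distance from $y$ is at most $5$. Hence $T(x,y)\le Y_i$. If $L_i\le2^{-k}$, then $Y_i\le\kappa/(k\log2)$.

By \eqref{eq:two-sided} and the Borel--Cantelli lemma, for large $n$ all cells within distance $2n$ of the origin have label greater than $n^{-C}$. Now \eqref{eq:cost}, with $\alpha_k=\kappa/(k\log2)$, shows that $x=x_*$ satisfies
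\begin{equation}\label{eq:fast}
 \limsup_{n\to\infty}\frac{\inf\{T(x,y):y\in\eta,\ |y-x|\ge n\}}{\log\log n}\le\frac{16\kappa}{\log2}.
\end{equation}
The points of $\eta$ satisfying \eqref{eq:fast} form a nonempty stationary process, independent of the initial frog. By Lemma \ref{lem:hit}, one of them wakes in finite time. Thus $M_{C\log\log n}\ge n$ for all large $n$, as required.
\end{proof}

\subsection{The planar upper bound}
We use the box-crossing property of the critical planar Boolean model \cite[Theorem 1.1]{ATT}. For rectangles of a fixed aspect ratio and side lengths at least $1$, the probability of a crossing by the discs of radius $1/2$ centred at $\eta$ is bounded away from $0$ and $1$. Let $A_k$ be the event that a vacant circuit surrounds the origin in $\{2^k\le\|x\|_\infty\le2^{k+1}\}$. Planar duality and Harris's inequality give $\Pp(A_k)\ge c$. The events $A_k$ for even $k\ge2$ are independent.

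\begin{proof}[Proof of the second assertion of Theorem \ref{thm:brownian}]
The mean number of frogs starting in $\{\|x\|_\infty\le2^{k+1}\}$ is at most $C4^k$. Choose $c_1\in(0,1)$ small, depending on $r$. Gaussian tails and the Borel--Cantelli lemma give a finite random $k_*\ge2$ such that, for $k\ge k_*$, each of these frogs satisfies
\begin{equation}\label{eq:slow}
 \sup_{s\le c_1/k}|W^x_s|<1-r,\qquad\sup_{s\le k}|W^x_s|<2^{k-2}.
\end{equation}

Consider any sequence in the definition of $T(0,y)$, where $\|y\|_\infty>2^{K+1}$. For each even $k\in[k_*,K]$ such that $A_k$ occurs, assign $k$ to the first step $(x,x')$ that passes from the inside of the circuit to the outside. This step has $\|x\|_\infty\le2^{k+1}$ and $|x-x'|>1$. By \eqref{eq:slow}, $t(x,x')\ge c_1/k$.

If several indices are assigned to one step, let $k$ be the largest. Then $\|x\|_\infty\le2^{k-1}$ and $\|x'\|_\infty\ge2^k$, so \eqref{eq:slow} gives $t(x,x')\ge k$. This exceeds the sum of $c_1/k'$ over all the indices $k'$ assigned to the step. Consequently,
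\[
 T(0,y)\ge c_1\sum_{\substack{k_*\le k\le K\\ k\text{ even}}}\frac{\one_{A_k}}k .
\]
The series $\sum_{k\text{ even}}(\one_{A_k}-\Pp(A_k))/k$ converges almost surely, since its terms are independent and centred with summable variances. So $T(0,y)\ge c\log K$ for all large $K$, uniformly over such $y$. This excludes explosion and gives $\log\log M_t\le Ct$ for large $t$.
\end{proof}

\section{Explosion through narrow gaps}\label{sec:touch}

In this section $r=1$. A \emph{chain} is a sequence of distinct points with consecutive distances at most $1$. The \emph{gap} between $x$ and $y$ is $g(x,y)=\max\{|x-y|-1,0\}$.

\subsection{Critical contacts}
The constant in the next lemma does not depend on the obstacle $K$.

\begin{lemma}\label{lem:contacts}
Let $K\subset\R^d$ be a closed set with bounded complement, which is a union of closed unit balls. Write $\delta(x)$ for the distance from $x$ to $K$, and suppose that $\delta(0)>3$. Let $E_h$ be the event that a chain leads from $0$, through points of $\eta\setminus K$, to a point $z\in\eta$ with $0<\delta(z)\le h$. There is $c_*=c_*(d)>0$ such that
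\[
 \liminf_{h\downarrow0}h^{-1}\Pp_{\lambda_c}(E_h)\ge c_* .
\]
\end{lemma}

\begin{proof}
\emph{Contacts with a buffer.}
Put $U=\{\delta>2\}$. Let $\mathcal C$ consist of $0$ and the points joined to it by chains in $\eta\cap U$, and let $\mathcal C^+$ be its closed unit neighbourhood. For $\lambda>\lambda_c$, the probability $\vartheta$ that an infinite chain starts at $0$ and continues in $\eta$ is positive. The last point of such a chain in $\mathcal C^+$ is not in $\mathcal C$, so it lies outside $U$. Given $\mathcal C$, the process outside $\mathcal C^+\cap U$ is Poisson. Summing over the possible last points gives
\[
 \vartheta\le\lambda\,\Ee_\lambda|\mathcal C^+\setminus U|\,\vartheta ,
\]
where $|\cdot|$ denotes volume. Cancel $\vartheta$ and let $\lambda\downarrow\lambda_c$ to obtain $\lambda_c\Ee_{\lambda_c}|\mathcal C^+\setminus U|\ge1$.

Take a grid of cubes of diameter $1/10$, and let $\mathcal Q$ be the finite family of those meeting $\{2<\delta\le3\}$. For $Q\in\mathcal Q$, let $A_Q$ be the event that $\mathcal C\cap\eta$ meets $Q$. Every point of $\mathcal C^+\setminus U$ is within distance $1$ of a cube for which $A_Q$ occurs. Hence $\sum_Q\Pp(A_Q)\ge c$. By passing to one of boundedly many subfamilies and decreasing $c$, we may assume that the cubes of $\mathcal Q$ are at mutual distances greater than $8$.

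\smallskip
\noindent\emph{Crossing the buffer.}
For $Q\in\mathcal Q$, choose $x\in Q$ with $2<\delta(x)\le3$ and a nearest point $w\in K$. Put $u=(x-w)/\delta(x)$. Let $B_Q$ be the event that each ball
\[
 B(w+ju/2,\,1/10),\qquad1\le j\le\lfloor2\delta(x)\rfloor,
\]
contains a point of $\eta$. There are at most six balls, and they lie in $\{\delta\ge2/5\}$. Harris's inequality gives $\Pp(A_Q\cap B_Q)\ge c\Pp(A_Q)$. The number $N$ of cubes for which both events occur thus has $\Ee N\ge c$.

For $h\le1/10$, put
\[
 D_Q=\{z\in B(w,2/5):0<\delta(z)\le h\}.
\]
On $A_Q\cap B_Q$, a point of $\eta$ in $D_Q$ forces $E_h$. We check that $|D_Q|\ge ch$. Some closed unit ball in $K$ contains $w$. It is disjoint from the open ball $B(x,\delta(x))$, so its centre is $w-u$. Let $v\perp u$ with $|v|\le1/10$. The segment from $w+v-u/4$ to $w+v+u/4$ lies in $B(w,2/5)$, starts in $K$, and ends where $\delta\ge3/20>h$. Since $\delta$ is $1$-Lipschitz, this segment meets $D_Q$ in length at least $h$. Integrating over $v$ gives the bound.

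The sets $D_Q$ are disjoint, and they avoid the region $\{\delta\ge2/5\}$ that determines $N$. Therefore $\Pp(E_h)\ge\Ee[1-e^{-chN}]$. Divide by $h$ and apply Fatou's lemma.
\end{proof}

\subsection{Almost-sure explosion}

\begin{lemma}\label{lem:gaps}
At $\lambda_c$, there is almost surely an infinite sequence of distinct points $x_1,x_2,\ldots$ of $\eta$ with $\sum_ig(x_i,x_{i+1})<\infty$.
\end{lemma}

\begin{proof}
For $x\in\R^d$, let $\Delta_n(x)$ be the least total gap of a sequence $x=x_0,x_1,\ldots,x_m$, where $m\ge1$, the intermediate points lie in $\eta$, and $x_m$ is any point with $|x_m|\ge n$. The function $\Delta_n$ is $1$-Lipschitz. For $t\ge0$, the closed set $K_t=\{\Delta_n\le t\}$ has bounded complement. It is the union of the closed balls of radius $1+t-\Delta_n(y)$ centred at the points $y\in\eta\cap K_t$ and at the points with $|y|\ge n$. In particular, it is a union of closed unit balls.

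Let $K_t^{(m)}$ be the corresponding set when at most $m$ intermediate points are allowed. The set $K_t^{(0)}$ is deterministic, and $K_t^{(m+1)}$ is determined by $\eta\cap K_t^{(m)}$. These sets increase to $K_t$ in finitely many steps. By Section \ref{sec:poisson}, given $K_t$, the process outside $K_t$ is Poisson.

If $\Delta_n(0)>t+3$, the origin is at distance greater than $3$ from $K_t$. Whenever this distance exceeds $3$, the event $E_h$ of Lemma \ref{lem:contacts} for $K=K_t$ implies $t<\Delta_n(0)\le t+h$. Put $\Phi(t)=\Pp(\Delta_n(0)\le t)$. By Lemma \ref{lem:contacts} and Fatou's lemma,
\[
 \Phi'(t)\ge c_*\Pp(\Delta_n(0)>t+3)
\]
wherever the derivative exists. Since $\Phi$ is nondecreasing, it is differentiable almost everywhere and $\int_0^\infty\Phi'\le1$. Thus $\Ee\Delta_n(0)\le3+1/c_*$ for every $n$.

The increasing limit $\Delta$ of $\Delta_n(0)$ is therefore finite almost surely. The optimal sequences may be taken without repetitions, and their steps have length at most $\Delta+1$. As $\eta$ is locally finite, K\"onig's lemma gives an infinite sequence of total gap at most $\Delta$.
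\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:touch}]
Condition on $\eta$ and fix a sequence as in Lemma \ref{lem:gaps}. The times $t_i=t(x_i,x_{i+1})$ are independent. Put $g_i=g(x_i,x_{i+1})$ and $b=(d-1)/2$. If $g_i=0$, then $t_i=0$. Otherwise, the distance from the moving frog to $x_{i+1}$ is a Bessel process started at $1+g_i$. Its drift is at most $b$ until it reaches $1$. So $t_i$ is at most the time at which a one-dimensional Brownian motion with drift $b$, started at $0$, reaches $-g_i$. The Laplace transform of the latter time gives
\[
 \Ee[e^{-t_i}\mid\eta]\ge e^{-\beta g_i},\qquad\beta=b+\sqrt{b^2+2}.
\]
Hence
\[
 \Pp\Bigl(\sum_{i\ge m}t_i<\infty\Bigm|\eta\Bigr)
 \ge\exp\Bigl(-\beta\sum_{i\ge m}g_i\Bigr)\longrightarrow1\qquad\text{as }m\to\infty .
\]
Let $\Xcal$ be the set of $x\in\eta$ such that $T(x,\cdot)$ is bounded on an infinite subset of $\eta$. We have shown that $\Xcal$ is almost surely nonempty. It is stationary and independent of the initial frog. By Lemma \ref{lem:hit}, a point of $\Xcal$ wakes in finite time, and the model explodes.
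\end{proof}

\end{document}
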